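\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks,citecolor=cyan,linkcolor=magenta]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\del}{\partial}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\WUC}{WUC}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
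\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}

\begin{document}

\title{Universal circles are deformation invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a hyperbolic rational homology $3$-sphere. We show that the action of $\pi_1(M)$ on the Thurston--Calegari--Dunfield universal circle of a taut foliation does not change, up to semiconjugacy, when the foliation is deformed through taut foliations. The set of all universal circle actions, defined without the axiom on incomparable leaves, is also a deformation invariant, and it takes only finitely many values. The invariance results hold in every closed hyperbolic $3$-manifold for foliations without invariant transverse measure. No transverse pseudo-Anosov flow is assumed.
\end{abstract}
\maketitle

\section{Introduction}

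Thurston's universal circle \cite{Thu98,CD03} is built from the asymptotic behavior of the leaves of a taut foliation. Its ingredients are fragile. An arbitrarily small perturbation can destroy compact leaves, make the leaf space branch, and change the directions in which neighboring leaves stay close. One might therefore expect the resulting circle action to vary with the foliation.

Landry--Minsky--Taylor found circles that do not vary. The boundary of the flow space of a pseudo-Anosov flow is a universal circle for all the foliations almost transverse to that flow at once \cite{LMT}. In this article we show that such simultaneity is a general property of universal circles, and that Thurston's construction itself is constant along deformations.

Throughout, $M$ is a closed, connected, oriented hyperbolic $3$-manifold, $G=\pi_1(M)$, and foliations are cooriented and of class $C^0$.

\subsection{Circle actions from taut foliations}

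Let $\FF$ be a taut foliation of $M$. Each leaf $\lambda$ of its lift to $\wt M$ has an ideal circle $\del\lambda$. A \emph{weak universal circle} for $\FF$ is an action of $G$ on a circle $C$ together with a continuous, equivariant family of monotone maps $C\to\del\lambda$. The universal circles of \cite{LMT} are the faithful weak universal circles that satisfy one more axiom, concerning incomparable leaves. That axiom was absent from Thurston's original definition; see \cite[\S5]{LMT}. We write
\[
\WUC(\FF)\subset \Hom(G,\Homeo^+(S^1))
\]
for the set of actions that underlie weak universal circles for $\FF$.

The construction of Thurston and Calegari--Dunfield gives a particular universal circle, satisfying all the axioms, called the \emph{leftmost} circle. Its mirror image gives the \emph{rightmost} circle. The construction depends on a constant bounding the width of markers, which we always take to be sufficiently small. See Section~\ref{sec:leftmost}.

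\subsection{Deformations}

A \emph{deformation} is a path of taut foliations whose plaques vary continuously; see Section~\ref{sec:families}. For example, any path of $C^1$ taut foliations with continuously varying tangent planes is a deformation.

We call a foliation \emph{measure-free} if it has no nonzero invariant transverse measure. For a taut foliation, such a measure defines a nonzero class in $H^1(M;\R)$. So if $M$ is a rational homology sphere, every taut foliation is measure-free.

\subsection{Summary of main results}

\begin{theorem}[Invariance of Thurston's circle]\label{th:leftmost}
If $\FF_0$ and $\FF_1$ are joined by a deformation through measure-free taut foliations, then the actions of $G$ on their leftmost universal circles are semiconjugate. The same holds for their rightmost circles.
\end{theorem}

When both actions have all orbits dense, they are therefore conjugate. The other circles of a foliation persist as well.

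\begin{theorem}[All circles are simultaneous]\label{th:all}
If $\FF_0$ and $\FF_1$ are joined by a deformation through measure-free taut foliations, then $\WUC(\FF_0)=\WUC(\FF_1)$.
\end{theorem}

Half of this needs no hypothesis on measures, and allows the action to be perturbed too.

\begin{theorem}[Stability]\label{th:stable}
Let $(\FF_t)$ be any family of taut foliations and let $\rho\in\WUC(\FF_{t_0})$. Then $\rho'\in\WUC(\FF_t)$ for all $(t,\rho')$ sufficiently close to $(t_0,\rho)$.
\end{theorem}

We in fact prove that $\WUC$ is locally constant among measure-free taut foliations. With a compactness argument, this gives the following.

\begin{theorem}[Finiteness]\label{th:finite}
If $M$ is a rational homology sphere, then only finitely many sets $\WUC(\FF)$ occur as $\FF$ ranges over the taut foliations of $M$. In particular, there are finitely many faithful circle actions of $G$ such that every taut foliation of $M$ has one of them as a weak universal circle.
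\end{theorem}

The proofs have three ingredients. A shadowing argument moves a circle from one foliation to nearby foliations (Section~\ref{sec:straight}). To move it along a whole path, we prove that the sections of all weak universal circles of all foliations in the path are equicontinuous (Section~\ref{sec:equi}). It remains to see that the leftmost circle stays leftmost. For this we show that the translation number of each element of $G$ on the leftmost circle varies continuously and takes only countably many values (Section~\ref{sec:leftmost}).

\subsection{The circles and flows of a deformation class}

These results bear on a question of Calegari \cite[\S8]{Cal02}.

\begin{question}
Which universal circles can occur for a given foliation, and for a given manifold?
\end{question}

Earlier answers treat special classes of foliations: $\R$-covered foliations and those with one-sided branching \cite{Cal00,Cal03}, finite depth foliations \cite{Hua24,LT26}, and Anosov foliations \cite{BT25,Buc26}. The closest precedents for deformation invariance concern other objects. Vogel proved that the contact structure approximating a smooth foliation without torus leaves is, with few exceptions, a deformation invariant \cite{Vog16}; see also Bowden \cite{Bow16}. Matsumoto proved that surface group actions with maximal Euler number are rigid \cite{Mat87}, and Bowden--Mann proved the stability of boundary actions by straightening quasigeodesics \cite{BM22}. Theorem~\ref{th:stable} is a leafwise counterpart of these last two results.

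Landry--Minsky--Taylor conjectured that universal circle actions of non $\R$-covered foliations come from pseudo-Anosov flows \cite[Conjecture 1.5]{LMT}. Combining their main theorem with ours gives the following.

\begin{corollary}
Let $\FF_0$ be almost transverse to a pseudo-Anosov flow with flow space $\orb$, and suppose $\FF_0$ deforms to $\FF_1$ through measure-free taut foliations. Then $\del\orb$ is a weak universal circle for $\FF_1$. If the leftmost action of $\FF_0$ is semiconjugate to the action on $\del\orb$, then so is that of $\FF_1$.
\end{corollary}

We leave three things open. We do not prove Theorems~\ref{th:leftmost} and~\ref{th:all} in the presence of invariant measures. We do not show that the axiom on incomparable leaves survives the deformation of an arbitrary circle; this affects Theorems~\ref{th:all}--\ref{th:finite}, but not Theorem~\ref{th:leftmost}. Finally, we deform circles and not flows, so the following remains a conjecture.

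\begin{conjecture}
The set of pseudo-Anosov flows almost transverse to a taut foliation, up to orbit equivalence, is a deformation invariant.
\end{conjecture}

\section{Families, sections, and circles}

\subsection{Families of taut foliations}\label{sec:families}

Let $T$ be a compact interval or a convergent sequence with its limit. A \emph{family} $(\FF_t)_{t\in T}$ consists of taut foliations, all positively transverse to one smooth flow, whose plaques vary continuously. This means that in small flow boxes $D^2\times I$ the plaques of $\FF_t$ are the graphs $z\mapsto f(z,y,t)$ of a continuous function $f$ that is increasing in $y$. A \emph{deformation} is a finite concatenation of isotopies and families over intervals. Every $C^0$ foliation is transverse to a smooth flow after an isotopy \cite{Cal01}.

A family makes $M\times T$ into a compact surface lamination, whose leaves get smooth structures from the projections to $D^2$. The leaves are conformally hyperbolic. By Candel's theorem \cite{Can93}, they carry hyperbolic metrics that vary continuously over $M\times T$. The ideal circles of the lifted leaves, and the topology on their union, do not depend on these choices.

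The unit tangent bundle of this lamination is isomorphic, isometrically on fibers, to $U\times T$ for a circle bundle $U\to M$. (If $T$ is a sequence we may first discard finitely many terms.) Each $\FF_t$ then determines an action of $\PSL_2\R$ on $U$, and these actions vary continuously with $t$.

We write $\LL$ for the leaf space of a lifted foliation, and $\lambda<\mu$ if a positive transversal runs from $\lambda$ to $\mu$. In that case $\mu$ is \emph{above} $\lambda$, and the two leaves are \emph{comparable}. For fixed $u,v\in\wt M$, the condition that the leaf through $v$ is above the leaf through $u$ is open in $t$.

\subsection{Sections}

Pull $U$ back to $\wt M$ and let $\wh U\to\wt M$ be its fiberwise universal cover. The lifts of deck transformations to $\wh U$ form a central extension $\wh G$ of $G$ by $\Z$. We write $\hat g$ for a lift of $g$.

A \emph{field} is a continuous section of $\wh U\to\wt M$. The difference of two fields is a real valued function, and $\wh G$ acts on fields preserving differences. A field is \emph{tame} if it is uniformly continuous for a metric lifted from $U$.

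A \emph{section of $\FF_t$} is a field whose vectors along each leaf $\lambda$ all point to a single point of $\del\lambda$. A section $s$ thus has a value $s(\lambda)$ in the universal cover $\wh\del\lambda$ of $\del\lambda$. If $s(\lambda)>s'(\lambda)$, then
\begin{equation}\label{eq:pi}
s-s'\ge\pi\quad\text{at some point of }\lambda.
\end{equation}
Indeed, take a point on the geodesic joining the two ideal points, or any point if they coincide.

\subsection{Weak universal circles}

\begin{definition}
A \emph{weak universal circle} $\CC$ for $\FF$ is an orientation preserving action of $G$ on a circle $C$, together with monotone degree one maps $m_\lambda\colon C\to\del\lambda$. We require that $m_\lambda(x)$ be continuous in $(\lambda,x)$ and that $m_{g\lambda}(gx)=g\,m_\lambda(x)$.
\end{definition}

Lifting these data gives an action of $\wh G$ on $\wh C=\R$ and sections $s_x$, for $x\in\wh C$, such that
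\begin{equation}\label{eq:axioms}
s_x(u)\text{ is continuous in }(x,u)\text{ and nondecreasing in }x,\qquad \hat g s_x=s_{\hat gx}.
\end{equation}
The generator of the central $\Z$ acts by $x\mapsto x+1$ and $s\mapsto s+2\pi$. Conversely, such a collection of sections defines a weak universal circle. We call the $s_x$ the \emph{sections of $\CC$}. They are uniformly equicontinuous, since $C$ and $M$ are compact. In particular they are tame.

Let $\tau_\CC(\hat g)$ be the translation number of $\hat g$ on $\wh C$. We have $|\hat g^kx-x-k\tau_\CC(\hat g)|\le1$, and $s_y-s_x$ is everywhere within $2\pi$ of $2\pi(y-x)$. So every section $s$ of $\CC$ satisfies
\begin{equation}\label{eq:tau}
\big|(\hat g^ks-s)(u)-2\pi k\,\tau_\CC(\hat g)\big|\le4\pi\qquad\text{for all }u\in\wt M,\ k\ge1.
\end{equation}

By a theorem of Matsumoto \cite{Mat86}, a circle action is determined up to semiconjugacy by its rotation numbers and the cocycle $\tau(\hat g\hat h)-\tau(\hat g)-\tau(\hat h)$. Hence $\tau_\CC\colon\wh G\to\R$ determines the semiconjugacy class of the action.

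\section{Monotone maps from almost parallel fields}\label{sec:straight}

A continuous unit vector field $V$ on $\HH^2$ is \emph{$\epsilon$-parallel} if, whenever $d(u,u')\le10$, the ideal endpoints of $V(u)$ and $V(u')$ subtend an angle at most $\epsilon$ at $u$. A field on $\wt M$ is $\epsilon$-parallel for $\FF_t$ if it is so on every leaf.

\begin{lemma}[Straightening]\label{lem:straight}
For each $\eta\in(0,\pi/2)$ there is $\epsilon>0$ such that every field $V$ that is $\epsilon$-parallel for $\FF_t$ is within $\eta$ of a unique section $V^*$ of $\FF_t$. The map $V\mapsto V^*$ is $\wh G$-equivariant, order preserving, and continuous for locally uniform convergence. It preserves tameness.
\end{lemma}

\begin{proof}
Uniqueness and preservation of order follow from \eqref{eq:pi}, and equivariance follows from uniqueness. For existence we work in one leaf, and may assume that $\eta$ is small.

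Given $u$, put $u_0=u$ and $u_{k+1}=\exp V(u_k)$. This broken geodesic has unit sides and turning angles at most $\epsilon$. For small $\epsilon$ it therefore converges to an ideal point $p(u)$, and its vertex set lies at Hausdorff distance at most $1$ from the ray $[u,p(u))$. The direction from $u$ to $u_k$ converges, at a uniform rate, to the direction $V^*(u)$ of this ray, which is within $\eta$ of $V(u)$. The uniform rate gives the claims about continuity and tameness.

We must show that $p$ is constant on the leaf. Note that $p(u_k)=p(u)$. Also, if $d(u,u')\le10$, then the angle subtended by $p(u)$ and $p(u')$ at $u$ tends to $0$ with $\eta$ and $\epsilon$.

Suppose that $d(u,u')\le1$ and that $p=p(u)$ differs from $p'=p(u')$. Let $w$ be the last point of $[u,p)$ within distance $2$ of $[u',p')$. There are vertices $u_j$ and $u'_k$ within distance $3$ of $w$, so $p$ and $p'$ subtend a very small angle at $w$. Then $[w,p)$ closely follows $[w,p')$ for a long time, while $[w,p')$ approaches $[u',p')$ exponentially fast. This contradicts the choice of $w$.
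\end{proof}

\begin{lemma}\label{lem:near}
Let $\mathcal S$ be a uniformly equicontinuous set of fields and let $\epsilon>0$. There is $\delta>0$ such that if $s\in\mathcal S$ is a section of $\FF_t$ and $d(t,t')<\delta$, then $s$ is $\epsilon$-parallel for $\FF_{t'}$.
\end{lemma}

\begin{proof}
Let $A<\PSL_2\R$ be the affine subgroup that preserves forward endpoints of unit vectors. Let $K\subset A$ be the compact set of elements that move base points by at most $10$. Fix $v=s(u)$ and $k\in K$. For the action of $\FF_t$, the vector $vk$ is a value of $s$. For the action of $\FF_{t'}$, it is therefore uniformly close to a value of $s$. By equicontinuity it is uniformly close to the value of $s$ at its own base point, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stable}]
Let $s_x$ be the sections of a weak universal circle for $\FF_{t_0}$ with action $\rho$. For $t$ near $t_0$, Lemmas~\ref{lem:straight} and~\ref{lem:near} give sections $s_x^*$ of $\FF_t$. These again satisfy \eqref{eq:axioms}, so $\rho\in\WUC(\FF_t)$.

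If $\rho'$ is close to $\rho$, a partition of unity gives a nearly flat isomorphism between their flat circle bundles. That is, there are homeomorphisms $\psi_u$ of $S^1$, continuous in $u\in\wt M$, with $\psi_{gu}\rho'(g)=\rho(g)\psi_u$. They are as close to the identity as we like for $u$ in a given compact set. Lift them to $\R$ and put $V_x(u)=s_{\psi_u(x)}(u)$. These fields satisfy \eqref{eq:axioms} for $\rho'$. They are $\epsilon$-parallel for $\FF_t$ near a fundamental domain, and hence everywhere by equivariance. Straightening them shows that $\rho'\in\WUC(\FF_t)$.
\end{proof}

We call the circle with sections $s_x^*$ the \emph{continuation} of the original one to $\FF_t$. The two have the same action of $\wh G$, and so the same translation numbers.

\section{Equicontinuity at infinity}\label{sec:equi}

The neighborhood of $t_0$ in Theorem~\ref{th:stable} depends on the modulus of continuity of the circle. A priori that modulus could degenerate under repeated continuation. The goal of this section is to rule this out.

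\begin{theorem}\label{th:equi}
Let $(\FF_t)_{t\in T}$ be a family of measure-free taut foliations. The set of all tame sections of all the $\FF_t$ is uniformly equicontinuous.
\end{theorem}

The proof uses directions in which nearby leaves come together, as in the Leaf Pocket Theorem \cite[\S5]{CD03}. We need such directions to survive perturbation, and we obtain them from a ping-pong configuration.

\subsection{Ping-pong near a minimal set}

Let $J\subset\wt M$ be a compact flow segment. We say that $g\in G$ \emph{returns} $J$ if every leaf meeting $J$ meets the interior of $gJ$. A leaf meets a transversal at most once. So there is a \emph{return map} $f_g\colon J\to J$, defined by requiring that $y$ and $gf_g(y)$ lie in the same leaf. If $g$ and $h$ return $J$, then so does $gh$, and $f_{gh}=f_h\circ f_g$.

The next lemma is the classical construction of a resilient leaf. Gabai--Li use the same construction to find closed curves that persist in a sequence of laminations \cite[\S3]{GL26}.

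\begin{lemma}\label{lem:pingpong}
Let $Y$ be a minimal set of a measure-free taut foliation. There is a flow segment $J$ whose interior meets the preimage of $Y$, and there are $a,b\in G$ that return $J$, such that $f_a(J)\cap f_b(J)=\varnothing$. Moreover, $a$ and $b$ freely generate a quasi-isometrically embedded subgroup of $G$.
\end{lemma}

\begin{proof}
A minimal set that has no holonomy as a lamination carries an invariant transverse measure \cite{Sac65}; see also \cite{Pla75}. So some loop in $Y$ has a holonomy map $h$, on a short flow segment, that moves points of $Y$ arbitrarily near its fixed point. After possibly inverting $h$, there is $y\in Y$ such that $h^n(y)$ converges strictly monotonically to a point $z\in Y$. Let $J=[z,y]$.

The leaf through $z$ is dense in $Y$, so it passes near both $h(y)$ and $h^2(y)$. Thus there are holonomy maps $k_1,k_2$, defined near $z$, that send $z$ to distinct interior points of $J$. For large $n$, the maps $k_1h^n$ and $k_2h^n$ send $J$ to disjoint intervals in its interior. Lifting to $\wt M$ gives $a$ and $b$.

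The maps $f_{ab}$ and $f_{ba}$ have disjoint images, so $ab\ne ba$. Since $M$ is closed and hyperbolic, high powers of $a$ and $b$ generate a Schottky group. Replace $a$ and $b$ by these powers.
\end{proof}

\subsection{Barriers}

Apply Lemma~\ref{lem:pingpong} to a minimal set of $\FF_{t_0}$. For $t$ in a compact neighborhood $T_0$ of $t_0$, the elements $a$ and $b$ still return $J$ for $\FF_t$, with disjoint images. A \emph{barrier} for $\FF_t$ is a continuous choice of unit vectors $q(y)$, for $y\in J$, with the following property: a tame section of $\FF_t$ that points along $q$ at one point of $J$ does so at every point of $J$.

\begin{lemma}\label{lem:barrier}
There is $c>0$ such that each $\FF_t$, $t\in T_0$, has two barriers that make an angle of at least $c$ at every point of $J$. These barriers can be chosen from an equicontinuous set that is independent of $t$.
\end{lemma}

\begin{proof}
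Let $\omega=\omega_1\omega_2\cdots$ be an infinite word in $a$ and $b$, and let $w_k=\omega_1\cdots\omega_k$. For $t\in T_0$ and $y\in J$, put $y_k=f_{w_k}(y)$. The points $w_ky_k$ all lie in the leaf through $y$, and consecutive ones are a uniformly bounded distance apart in that leaf. They form a uniform quasigeodesic in $\wt M$. The inclusions of leaves in $\wt M$ are uniformly coarsely Lipschitz, so these points also form a uniform quasigeodesic in the leaf.

Let $q^t_\omega(y)$ be the unit vector at $y$ pointing to its endpoint. This is a uniform limit of the directions from $y$ to $w_ky_k$, so it is jointly continuous in $(\omega,t,y)$. Words with different first letters give quasigeodesics that diverge in $\wt M$, and hence in the leaf. By compactness, the corresponding vectors make an angle of at least some $c>0$.

Now fix $t$. The $2^m$ words of length $m$ have return maps with disjoint images, so one of these images has length at most $2^{-m}|J|$. By concatenating such words we obtain a word $\omega$, with either first letter, for which
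\[
\liminf_{k\to\infty}|f_{w_k}(J)|=0.
\]
We claim that $q^t_\omega$ is then a barrier.

Suppose a tame section $s$ points along $q^t_\omega$ at $y$ but not at $y'$. Let $\omega^k$ be $\omega$ with its first $k$ letters removed. At $y_k$, the section $w_k^{-1}s$ points along $q^t_{\omega^k}$. In the leaf of $y'$, the points $w_ky'_k$ stay a bounded distance from the geodesic joining the endpoints of $s(y')$ and $q^t_\omega(y')$. So at $y'_k$ the angle between $w_k^{-1}s$ and $q^t_{\omega^k}$ is bounded away from zero.

On the other hand, the translates of $s$ are equicontinuous, as are the $q^t_{\omega^k}$. Since $\liminf d(y_k,y'_k)=0$, this is a contradiction.
\end{proof}

\subsection{Swept intervals}

\begin{proof}[Proof of Theorem~\ref{th:equi}]
Fix $t_0\in T$ and $u\in\wt M$. Call a compact interval in the fiber $\wh U_u$ \emph{swept} if it is the Hausdorff limit of arcs $s_n(J_n)$, where $t_n\to t_0$, each $s_n$ is a tame section of $\FF_{t_n}$, and the $J_n$ are flow segments shrinking to $u$. Subintervals, $\wh G$-translates, and limits of swept intervals are swept.

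If $u'$ lies in the same leaf $\lambda$ of $\FF_{t_0}$ as $u$, then the identifications $\wh U_u\cong\wh\del\lambda\cong\wh U_{u'}$ also preserve swept intervals. To see this, move $J_n$ by the holonomy of $\FF_{t_n}$ along a fixed path from $u$ to $u'$. The resulting segments shrink to $u'$, and the corresponding identifications of fibers converge to the one for $\lambda$.

Suppose the theorem fails. Sections are uniformly equicontinuous along leaves, so the failure occurs along short flow segments. By compactness of $M\times T$, for some $t_0$ there is a nondegenerate swept interval. Move its base point in the leaf toward an interior point of the corresponding ideal arc. Unless the length of the interval is already at least $2\pi$, it tends to $2\pi$. Translating and taking a limit, we obtain a swept interval of length $2\pi$.

Let $Z\subset\wt M$ be the set of base points of swept intervals of length $2\pi$. It is nonempty, closed, $G$-invariant, and a union of leaves of $\FF_{t_0}$. So it contains the preimage of a minimal set, and hence an interior point $u$ of a segment $J$ as in Lemma~\ref{lem:pingpong}.

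By Lemma~\ref{lem:barrier}, for $t$ near $t_0$ each tame section of $\FF_t$ either follows one of the two barriers over $J$ or is disjoint from both. Thus every swept interval at $u$ has length at most $2\pi-c$, contradicting $u\in Z$.
\end{proof}

Together with Section~\ref{sec:straight}, this gives the following.

\begin{corollary}\label{cor:local}
Let $(\FF_t)$ be a family of measure-free taut foliations and let $\eta\in(0,\pi/2)$. There is $\delta>0$ such that whenever $d(t,t')<\delta$, every weak universal circle for $\FF_t$ has a continuation to $\FF_{t'}$ that moves its sections by at most $\eta$. In particular $\WUC(\FF_t)=\WUC(\FF_{t'})$.
\end{corollary}

Since intervals are connected, Theorem~\ref{th:all} follows.

\section{Leftmost universal circles}\label{sec:leftmost}

In this section all foliations are taut and measure-free.

\subsection{Markers and special sections}

We first recall the construction of \cite[\S6]{CD03}, orienting ideal circles so that ``further left'' means ``larger.''

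Any two leaves are joined in $\LL$ by a unique minimal \emph{zigzag}. This is a finite sequence of segments, possibly degenerate, that alternately ascend and descend. The last leaf $\alpha$ of one segment and the first leaf $\beta$ of the next are distinct and nonseparated, and we call $(\alpha,\beta)$ a \emph{corner}. After an ascending segment, $\alpha$ and $\beta$ are common limits of leaves above both. After a descending segment, they are common limits of leaves below both.

A \emph{marker} is a map $I\times[0,\infty)\to\wt M$ sending each $\{y\}\times[0,\infty)$ to a geodesic ray in a leaf and each $I\times\{r\}$ to a transversal of length at most $\epsilon_0$. Any sufficiently small $\epsilon_0$ can be used. The endpoints of the rays form an arc at infinity, also called a marker. A section over an interval of $\LL$ is \emph{admissible} if it crosses no marker.

\begin{lemma}\label{lem:marker}
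If $\epsilon_0$ is small enough, a tame section contains every marker that it meets.
\end{lemma}

\begin{proof}
For small $\epsilon_0$, the tangent vectors to the rays are nearly constant along each transversal of a marker. By Theorem~\ref{th:equi}, so is every tame section. A tame section tangent to one ray therefore makes an acute angle with each of the other rays at all times. So it points to their endpoints.
\end{proof}

Fix such an $\epsilon_0$. For $p\in\wh\del\lambda$, Calegari--Dunfield define a \emph{special section} $e_p$ through $p$. It is the largest admissible section from $p$ over each ascending interval, and the smallest over each descending interval. It is extended to the rest of $\LL$ by a rule for turning corners, recorded in (L4) below. The special sections are sections of the leftmost circle $\CC$, and they have these properties.

\begin{enumerate}[label=(L\arabic*)]
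\item $e_p(\lambda)=p$ and $\hat ge_p=e_{\hat gp}$.
\item Let $s$ be a tame section. If $s(\lambda)\le p$, then $s\le e_p$ above $\lambda$. If $s(\lambda)\ge p$, then $s\ge e_p$ below $\lambda$.
\item Let $q=e_p(\mu)$. If $\mu>\lambda$, then $e_q=e_p$ above $\mu$. If $\mu<\lambda$, then $e_q=e_p$ below $\mu$.
\item Suppose a zigzag from $\lambda$ has a corner $(\alpha,\beta)$, and let $q=e_p(\beta)$. Modulo $2\pi$, the point $q$ depends only on $(\alpha,\beta)$. On the rest of the zigzag, $e_p=e_q$.
\end{enumerate}

Properties (L1) and (L4) are part of the construction. By Lemma~\ref{lem:marker}, following one tame section and then switching to another at a common point gives an admissible section. So (L2) and (L3) follow from the extremality of $e_p$. From now on we use only (L1)--(L4).

\subsection{Sections that do not cross the leftmost circle}

We say that a section $s$ \emph{overtakes} a section $s'$ if there are leaves $\lambda<\mu$ with $s(\lambda)<s'(\lambda)$ and $s(\mu)>s'(\mu)$.

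\begin{lemma}\label{lem:overtake}
No tame section overtakes a section of the leftmost circle $\CC$.
\end{lemma}

\begin{proof}
Let $e$ be a section of $\CC$, and suppose $s(\lambda)<p<e(\lambda)$. Then $s\le e_p$ above $\lambda$ by (L2). Also $e_p\le e$ everywhere, because the sections of $\CC$ are totally ordered.
\end{proof}

The next lemma turns information about comparable leaves into a bound over all of $\wt M$.

\begin{lemma}\label{lem:bounded}
Let $s$ be a tame section that is not overtaken by any section of $\CC$. Then for each section $e$ of $\CC$, the function $s-e$ has oscillation at most $8\pi$ on $\wt M$.
\end{lemma}

\begin{proof}
Say that $s$ is \emph{extremal upward} at $\sigma$ if $s=e_{s(\sigma)}$ above $\sigma$, and define \emph{extremal downward} similarly. At each leaf, $s$ is extremal in at least one direction. Otherwise (L2) shows that $e_{s(\sigma)}$ overtakes $s$.

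We claim that if $s$ is extremal in the direction of travel at a leaf $\sigma$ of a zigzag, then it remains so and equals $e_{s(\sigma)}$ on the rest of the zigzag. Along a segment this is (L3). By symmetry, it is enough to treat a corner $(\alpha,\beta)$ that follows an ascending segment.

Let $p=s(\alpha)$, so that $s=e_p$ above $\alpha$. By continuity, $s$ and $e_p$ have the same value $q$ at $\beta$. As $p'$ decreases to $p$, the sections $e_{p'}$ decrease to a section $\bar e\ge e_p$ of $\CC$ through $p$. By (L2), $\bar e=e_p$ above $\alpha$, so $\bar e(\beta)=q$. By (L4), $e_{p'}(\beta)\in q+2\pi\Z$. Hence $e_{p'}(\beta)=q$ for some $p'>p$. On leaves just above $\alpha$ and $\beta$ we now have
\[
e_q\ge e_{p'}>e_p=s.
\]
So $s$ is not extremal upward at $\beta$, and it must be extremal downward there. With (L4), this proves the claim.

Now take the zigzag between any two leaves. Let $\alpha_1,\dots,\alpha_n$ be the last leaves of its segments. Let $i$ be the first index such that $s$ is extremal in the direction of travel at $\alpha_i$, and put $i=n$ if there is none. After $\alpha_i$, the section $s$ agrees with a section of $\CC$. If $i>1$, then $s$ is extremal in the reverse direction at $\alpha_{i-1}$. Applying the claim to the reversed zigzag, we see that $s$ also agrees with a section of $\CC$ up to $\alpha_{i-1}$. The remaining part of the zigzag is one segment and at most one corner, so it is covered by two transversals with a common leaf.

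On each of these at most four pieces, $s-e$ cannot take values on both sides of a multiple of $2\pi$. On the outer pieces this is because the sections of $\CC$ are ordered. On the transversals it follows from Lemma~\ref{lem:overtake} and the hypothesis. So $s-e$ varies by at most $2\pi$ over the leaves of each piece.
\end{proof}

\subsection{Translation numbers along a deformation}

Let $(\FF_t)_{t\in T}$ be a family over an interval, and choose a leftmost circle $\CC_t$ for each $t$. We assume no compatibility among these choices. Fix $\hat g\in\wh G$ and put
\[
\tau(t)=\tau_{\CC_t}(\hat g).
\]

\begin{lemma}\label{lem:cont}
The function $\tau$ is continuous.
\end{lemma}

\begin{proof}
Let $t_n\to t$. It suffices to show that $\tau(t_n)\to\tau(t)$ along a subsequence. Choose sections $s_n$ of $\CC_{t_n}$ whose values at a point $u$ are bounded. By Theorem~\ref{th:equi}, a subsequence converges locally uniformly to a tame section $s$ of $\FF_t$.

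Let $e$ be a section of $\CC_t$. By Corollary~\ref{cor:local}, it is a uniform limit of tame sections $e_n$ of $\FF_{t_n}$. If $e$ overtook $s$, then $e_n$ would overtake $s_n$ for large $n$, contrary to Lemma~\ref{lem:overtake}. So Lemma~\ref{lem:bounded} applies to $s$, and for each $k$ it gives
\[
\big|(\hat g^ks-s)(u)-(\hat g^ke-e)(u)\big|=\big|(s-e)(g^{-k}u)-(s-e)(u)\big|\le8\pi.
\]
Applying \eqref{eq:tau} to $s_n$ and to $e$, we find that $\limsup|\tau(t_n)-\tau(t)|\le8/k$. Now let $k\to\infty$.
\end{proof}

Let $O\subset T$ be the open set of parameters for which some leaf $\lambda$ satisfies $g\lambda>\lambda$ or $g\lambda<\lambda$.

\begin{lemma}\label{lem:transversal}
The function $\tau$ is locally constant on $O$.
\end{lemma}

\begin{proof}
After possibly inverting $\hat g$, suppose that $g\lambda>\lambda$ for $\FF_t$. Let $\CC$ be any weak universal circle for $\FF_t$, let $s$ be one of its sections, and let $e=e_{s(\lambda)}$. On the leaf $g^k\lambda$ we have $\hat g^ks=\hat g^ke$, and $s\le e$ by (L2). So $\hat g^ks-s\ge\hat g^ke-e$ there, and \eqref{eq:tau} gives
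\[
\tau_\CC(\hat g)\ge\tau(t).
\]

For $t'$ near $t$, take $\CC$ to be the continuation of $\CC_{t'}$ to $\FF_t$ given by Corollary~\ref{cor:local}. This yields $\tau(t')\ge\tau(t)$. Since $g$ also moves a leaf of $\FF_{t'}$ upward, we may exchange $t$ and $t'$ to get the reverse inequality.
\end{proof}

\begin{lemma}\label{lem:integer}
If $t\notin O$, then $\tau(t)\in\Z$.
\end{lemma}

\begin{proof}
Suppose first that $g$ fixes a leaf $\lambda$. Then it fixes a point of $\del\lambda$, so $\hat gp=p+2\pi n$ for some $p\in\wh\del\lambda$ and $n\in\Z$. Applying \eqref{eq:tau} to $e_p$ on $\lambda$ gives $\tau(t)=n$.

Otherwise $g$ has no fixed point in $\LL$. It then has an axis: there is a leaf $\lambda$ such that $g\lambda$ separates $\lambda$ from $g^2\lambda$ \cite{Bar98}, \cite[Theorem A]{Fen03}. The zigzags from $g^k\lambda$ to $g^{k+1}\lambda$ concatenate to a single infinite zigzag. Each of them has a corner, because $\lambda$ and $g\lambda$ are incomparable.

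Let $e$ be a special section based on $\lambda$, so that $\hat ge$ is a special section based on $g\lambda$. Apply (L4) to a corner between $g\lambda$ and $g^2\lambda$. It gives $n\in\Z$ such that $\hat ge-e=2\pi n$ on $g^k\lambda$ for all $k\ge2$. Translating and summing, we get $\hat g^me-e=2\pi mn$ on $g^{m+1}\lambda$. By \eqref{eq:tau}, $\tau(t)=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:leftmost}]
It suffices to treat one family over an interval. By Lemmas~\ref{lem:transversal} and~\ref{lem:integer}, the function $\tau$ takes countably many values. It is continuous by Lemma~\ref{lem:cont}, so it is constant. This holds for every $\hat g\in\wh G$, so the actions on the circles $\CC_t$ are all semiconjugate. Reversing the orientation of $M$ gives the statement for rightmost circles.
\end{proof}

Applied to a constant family, the proof also shows that the semiconjugacy class does not depend on the leafwise metric or on the small constant $\epsilon_0$.

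\section{Finitely many circles}

In this last section we prove Theorem~\ref{th:finite}. Recall that a \emph{Denjoy blowup} of a foliation replaces countably many leaves by product regions with product foliations.

\begin{proposition}\label{prop:compact}
Every sequence of taut foliations of $M$ has a subsequence that, after Denjoy blowups and isotopies, converges to a taut foliation in the sense of Section~\ref{sec:families}.
\end{proposition}

\begin{proof}
\emph{A common decomposition.} Blow up a dense set of leaves in each foliation. The result $\FF_n$ contains a nowhere dense essential lamination $\Lambda_n$ whose complementary regions are products. Gabai proved that, up to isotopy, every such lamination is fully carried by one of finitely many essential branched surfaces \cite[\S6]{Gab99}. So we may assume that one branched surface $B$ fully carries every $\Lambda_n$, and that the horizontal boundary of its fibered neighborhood $N(B)$ lies in $\Lambda_n$.

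No subarc of a fiber of $N(B)$ with distinct endpoints on $\Lambda_n$ is homotopic, rel endpoints, into a leaf \cite{GO89}. So the fibers cross each complementary region from one side to the other. By the uniqueness of $I$-bundle structures \cite{Wal68}, the product structure on each region can be isotoped to extend these fibers. In particular, the complementary regions of $N(B)$ are products. After isotopies, the fibers extend to a single flow transverse to every $\FF_n$, and $\FF_n$ is the product foliation outside $N(B)$.

Triangulate $B$ and the bases of these products compatibly. This cuts $M$ into finitely many prisms, fibered by the flow, whose tops and bottoms lie in leaves of every $\FF_n$. The sides of the prisms are unions of finitely many rectangles. The corners of the rectangles cut the union $E$ of the vertical edges into finitely many intervals. Up to isotopy along the flow, $\FF_n$ is determined by its holonomy maps across the rectangles. Let $h_1,\dots,h_k$ be these partial homeomorphisms of $E$ and their inverses.

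\emph{Normalization.} We use the averaging trick of Deroin--Kleptsyn--Navas \cite{DKN07}. Let $\ell$ be length on $E$, and put
\[
m=\sum_w(2k)^{-|w|}\,w_*\ell,
\]
where $w$ runs over all words in the $h_i$, each with its natural domain. The measure $m$ is nonatomic, satisfies $m\ge\ell$, and has total mass at most $2\ell(E)$. Each $h_i$ is $2k$-Lipschitz with respect to $m$. Reparametrize each of the finitely many intervals of $E$ proportionally to $m$. The holonomy maps then become bi-Lipschitz, with a constant independent of $n$.

Foliate each rectangle by straight segments joining corresponding points. Foliate each prism by coning the resulting circles, at their average heights, to a central fiber. This gives a foliation isotopic to $\FF_n$ that depends continuously on the holonomy maps. By the Arzel\`a--Ascoli theorem, a subsequence converges to a foliation $\FF$.

\emph{Tautness.} A Hausdorff limit of the $\Lambda_n$ is a sublamination of $\FF$ fully carried by $B$. It is therefore essential \cite{GO89}, and so has no torus leaves. Its complementary regions are $I$-bundles in which $\FF$ is transverse to the fibers. A torus leaf inside such a region would force a torus leaf in its boundary. Thus $\FF$ has no torus leaves, and it is taut \cite{Goo75}.
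\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:finite}]
All taut foliations of $M$ are measure-free. By shrinking the inserted product regions along a transverse flow, we see that a foliation is a limit of isotopic copies of any of its Denjoy blowups. So by Corollary~\ref{cor:local}, blowing up does not change $\WUC$.

If infinitely many sets $\WUC(\FF)$ occurred, Proposition~\ref{prop:compact} would give a convergent sequence of taut foliations for which they are all distinct. This contradicts Corollary~\ref{cor:local}.

For the last statement, choose one foliation for each set that occurs and take its leftmost action, which is faithful by \cite{CD03}.
\end{proof}

\end{document}
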